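\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{Construction}[equation]{Construction}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\ko}{\mathcal O}
\newcommand{\kt}{\mathcal T}
\newcommand{\km}{\mathfrak m}
\newcommand{\Mbar}{\overline{\mathfrak M}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title[Components of the moduli space of stable surfaces]{The connected components of the moduli space of stable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
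\begin{abstract}
We show that a complex scheme is isomorphic to a connected component of the moduli space of stable surfaces if and only if it is connected, projective and defined over a number field.

The surfaces we construct have no boundary and are Gorenstein, even local complete intersections. None of them is smoothable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every stable curve is a limit of smooth curves, but the moduli space of stable surfaces has components that contain no smooth surface at all. Examples were found by Tziolas \cite{Tzi10}. Rollenske showed that this happens already for Gorenstein surfaces with the invariants of a Godeaux surface \cite{Rol16}, and later that there are extra connected components for all invariants of minimal surfaces of general type \cite{Rol21}. Entire connected components have been described in special cases, for example in terms of moduli of curves \cite{vO05, Liu12}.

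So it is natural to ask which schemes occur as components. Let $\Mbar_{K^2,\chi}$ be the coarse moduli space of stable surfaces with given invariants, with its scheme structure. It is projective and defined over $\mathbb Q$ \cite{Kol23, Fuj18}, which restricts its components. We prove that there is no other restriction.

\begin{thmA}
A non-empty complex scheme $Z$ is isomorphic to a connected component of some $\Mbar_{K^2,\chi}$ if and only if it is connected, projective and can be defined over $\Qbar$. The component can be chosen such that all its members are non-smoothable Gorenstein stable surfaces with local complete intersection singularities.
\end{thmA}

In particular, the irreducible components, with their reduced structure, are exactly the projective varieties defined over $\Qbar$.

The closest earlier result is Vakil's Murphy's law \cite{Vak06}: up to smooth factors, every singularity of finite type over $\IZ$ occurs on the moduli space of surfaces of general type. Vakil also asks whether the smooth factors are needed. Theorem A has no such factors, and it prescribes the component globally.

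Like Vakil, we reduce arbitrary equations to a few standard ones and encode these in configurations of curves. His starting point is Mn\"ev's theorem \cite{Mne88}, which rests on addition and multiplication. These operations do not extend to $\IP^1\times\IP^1$, so compactifying such a construction introduces blow-ups and unwanted components. For pairs one can let the curves of a configuration collide by giving them small coefficients, but for surfaces without boundary there is no such freedom.

We therefore use only two kinds of equations, both compact from the outset: the group law of an elliptic curve $E$ and smooth curves in $E^2$. In Section \ref{sect: surface} we attach a stable surface to every solution of a system of such equations. The main step is Theorem \ref{thm: equations} in Section \ref{sect: equations}, by which these systems produce all projective schemes as finite quotients. The family is put together in Section \ref{sect: family} and shown to be universal at every point in Section \ref{sect: deformations}. Theorem A is proved in Section \ref{sect: proof}.

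Section \ref{sect: equations} borrows two ideas. Recovering addition and multiplication from slopes of curves by detecting tangency goes back to Zilber and Rabinovich in model theory, see the introduction of \cite{Cas24}. Recognising a full fibre of a finite map by the sum of its points is the trace test of \cite{SVW02}. These methods apply at general points, and most of our work goes into making them valid at every point and scheme-theoretically.

Our surfaces are reducible and their invariants are large. The theorem concerns the coarse space and not the stack, and we do not know if every projective scheme over $\Qbar$ occurs in the Gieseker moduli space.

\section{The surfaces}\label{sect: surface}

Let $E$ be the elliptic curve $y^2=x^3+1$. Its endomorphism ring is $\IZ[\rho]$, where $\rho$ is a primitive third root of unity. By a \emph{plane curve} we mean a smooth ample curve in $E^2$ defined over $\Qbar$.

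\begin{defin}
A \emph{system} is a finite list of equations of the two types
\[
\text{(I)}\quad \epsilon_0x_0+\epsilon_1x_1+\epsilon_2x_2=0,
\qquad\qquad
\text{(II)}\quad (x_0,x_1)\in C,
\]
where the $\epsilon_k$ are units of $\IZ[\rho]$ and $C$ is a plane curve, depending on the equation. Each entry $x_k$ is a variable with values in $E$ or a constant in $E(\Qbar)$. A system is \emph{trivalent} if every variable occurs exactly three times, some constant occurs, and the incidence graph of variables and equations is connected.
\end{defin}

Fix a trivalent system. Let $f\colon B\to E$ and $f'\colon B'\to E$ be the double covers $\zeta^2=x^3-a$ and $\zeta^2=x^3-a'$ for general $a,a'\in\Qbar$; these are curves of genus 4. On $S=B\times B'$ consider the maps
\[
g_k=\rho^kf+\rho^{-k}f'\colon S\to E\qquad(k=0,1,2).
\]
Then $g_0+g_1+g_2=0$ and $g=(g_0,g_1)\colon S\to E^2$ is finite and flat. We write $\Gamma_k(c)=g_k^{-1}(c)$ and $\Gamma(c)=\Gamma_0(c)$.

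The curve $\Gamma(c)$ is a ramified double cover of both $B$ and $B'$. It is singular only where both $f$ and $f'$ ramify, and there it has a node. Thus it is a connected stable curve. The units of $\IZ[\rho]$ fix $x^3$ and hence lift to $B$ and $B'$. This gives automorphisms of $S$ which identify $\Gamma_k(\epsilon c)$ with $\Gamma(c)$ for every unit $\epsilon$, simultaneously for all $c$.

Since $a$ and $a'$ are general, $\Gamma(c)$ is smooth for every constant $c$ of the system, and $g^{-1}(C)$ is smooth for every plane curve $C$ of the system. The latter curve is ample, so it is connected.

We will separate curves as follows. Let $V$ be a projective surface with local complete intersection singularities, and let $D_1,\dots,D_k$ be reduced Cartier divisors without common components. A finite subscheme $\xi\subset V$ is an \emph{admissible centre} if near each of its points $z$ it is the intersection of two of the $D_i$, and a Cartier divisor on every $D_i$ through $z$. The blow-up $\pi\colon\tilde V\to V$ in $\xi$ is locally a divisor $h_1t_2=h_2t_1$ in $V\times\IP^1$. From this one reads off that the exceptional divisor is $e=\sum_ze_z\cong\xi\times\IP^1$, that
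\[
R\pi_*\ko_{\tilde V}=\ko_V,\qquad K_{\tilde V}=\pi^*K_V+e,
\]
and that the strict transform $\tilde D_i=\pi^*D_i-\sum_{z\in D_i}e_z$ maps isomorphically to $D_i$.

\begin{Construction}\label{Construction}
We use three kinds of pieces. Each has a boundary consisting of disjoint Cartier divisors which are stable curves.

\emph{Gates.} Let $p=(c_0,c_1)\in E^2$. The gate of type (I) at $p$ is the blow-up of $S$ in $g^{-1}(p)$. Its boundary consists of the strict transforms of $\Gamma_0(c_0)$, $\Gamma_1(c_1)$ and $\Gamma_2(-c_0-c_1)$.

For the gate of type (II) assume $p\in C$ and put $R=g^{-1}(C)$. We first blow up $g^{-1}(p)$, and then the scheme-theoretic intersection of the strict transform of $R$ with those of $\Gamma_0(c_0)$ and $\Gamma_1(c_1)$. The boundary consists of the strict transforms of these three curves.

\emph{Junctions.} The junction at $c\in E$ is $\Gamma(c)\times\IP^1$ with boundary $\Gamma(c)\times\{0,1,\infty\}$.

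\emph{Caps.} Let $R$ be a smooth curve of genus at least 2 over $\Qbar$ and let $N\geq4$ be even. Choose distinct points $z_2,\dots,z_N\in R(\Qbar)$. Let $R_1\subset R^N$ be a general complete intersection curve of high degree over $\Qbar$ through $o_1=(z_2,z_2,z_3,\dots,z_N)$. It dominates every factor, avoids the loci where three coordinates agree, and is transversal at $o_1$ to the locus where the first two agree.

By \cite[Thm.~2.5]{Moc04} there is a finite map $R_1\to\IP^1$ that is branched only over $\{0,1,\infty\}$ and sends $o_1$ to a point outside this set. Let $R'\to\IP^1$ be its Galois closure, let $\sigma_1,\sigma_2$ generate the Galois group, and let $o\in R'$ lie over $o_1$.

In $R'\times R$ consider the graphs $\Delta_1,\dots,\Delta_N$ of the $N$ maps $R'\to R$ and the curve $R_0=\{o\}\times R$. The curves $\Delta_1,\Delta_2,R_0$ form an ordinary triple point, and no other point lies on three of the curves. The cap for $R$ is the blow-up of $R'\times R$ in all scheme-theoretic pairwise intersections. Its boundary consists of the strict transforms of the $N+1$ curves.

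\emph{Glueing.} Let $x$ be a solution of our system. Take a gate for every equation, at $p=(\epsilon_0x_0,\epsilon_1x_1)$ for type (I) and at $p=(x_0,x_1)$ for type (II). Every entry $x_k$ then corresponds to a boundary curve identified with $\Gamma(x_k)$.
\begin{itemize}
\item The three curves belonging to a variable are glued to the boundary of a junction.
\item A curve belonging to a constant $c$ is glued to $R_0$ in a cap for $\Gamma(c)$.
\item The curve $R$ in a gate of type (II) is glued to $R_0$ in a cap for $R$ with $N>R^2+1$.
\item In every cap we glue $\Delta_{2i-1}\cong R'$ to $\Delta_{2i}\cong R'$, by $\sigma_i$ for $i=1,2$ and by the identity for $i>2$.
\end{itemize}
This defines an involution $\tau$ on the boundary $\bar D$ of the disjoint union $\bar X$ of all pieces. Let $D=\bar D/\tau$ and let $X$ be the pushout of $\bar X\hookleftarrow\bar D\to D$.
\end{Construction}

The pushout exists as a scheme because $\bar X$ and $D$ are projective \cite{Fer03}. We denote by $\mathcal N$ the line bundle on $D$ which is the tensor product of the normal bundles in the two adjacent pieces.

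\begin{prop}\label{prop: stable}
The surface $X$ is a reducible stable surface with local complete intersection singularities, and $H^0(D,\mathcal N)=0$.
\end{prop}
\begin{proof}
The surface is connected because the system is. Near a node of the boundary a piece is a one-parameter deformation of that node. So it has the form $xy=u^k$ or $xy=0$, with boundary $u=0$, and the pair is semi-log-canonical there. Near any point of $D$ the surface $X$ has the form
\begin{equation}\label{eq: local}
uv=F(x,y,u,v)=0,
\end{equation}
where the two pieces are $u=F=0$ and $v=F=0$.

Next we look at points off the boundary. Junctions have normal crossings. All our centres lie in the smooth locus of the surface being blown up, and a curvilinear centre creates at most an $A_k$ singularity. The only other centres occur in gates of type (I) and have ideal $(s^2,t^2)$; they create normal crossing points and pinch points. Hence $X$ is semi-log-canonical and a local complete intersection.

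We check that $L=K_{\bar X}+\bar D$ is ample, which is clear on junctions. Any other piece has a birational map $\pi$ to a product $V$ of curves with $K_V$ ample, and $L$ is the sum of $\pi^*K_V$, an effective exceptional divisor and the boundary. Thus $L$ is big, and positive on curves that are neither contracted nor in the boundary. It is positive on the boundary by adjunction.

For the contracted curves we compute modulo pullbacks from $V$. If there is only one blow-up, then $L\equiv(1-k)e_z$ over a point $z$ lying on $k\geq2$ of the curves. In a gate of type (II) we have $L\equiv\tilde R-e$, where $e$ is the pullback of the first exceptional divisor. In both cases $L$ is positive on every contracted curve, so $L$ is ample by the Nakai--Moishezon criterion.

Finally, $\mathcal N$ has negative degree on every component of $D$. Indeed, $\Gamma_k(c)$ has trivial normal bundle in $S$ and in a junction, and in a gate each of its components meets the centre $g^{-1}(p)$. The graphs $\Delta_i$ are negative already in $R'\times R$. The strict transform of $R_0$ has self-intersection $1-N$, and that of $R$ at most $R^2$.
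\end{proof}

\section{The equations}\label{sect: equations}

In this section we work over $\Qbar$. We use freely that quotients by finite groups commute with base change.

\begin{defin}
Let $I$ be a finite set. A closed subscheme of $E^I$ is \emph{elementary} if it is an intersection of preimages of points under morphisms $E^I\to E$ and of plane curves under morphisms $E^I\to E^2$.

A closed subscheme $V\subset E^I$ is \emph{presentable} if there are a finite group $G$ permuting a finite set $I'$ and a $G$-invariant subscheme $M\subset E^I\times E^{I'}$, open and closed in an elementary subscheme, such that $M/G\to E^I$ is an isomorphism onto $V$.
\end{defin}

Taking fibre products, one sees that finite intersections of presentable subschemes are presentable, and so are their preimages under morphisms between powers of $E$.

Let $\alpha,\beta$ be the coordinates on $E^2$. The \emph{slope} of a plane curve $C$ is the finite map $\gamma=d\beta/d\alpha\colon C\to\IP^1$. A general member $C$ of a sufficiently ample linear system $|L|$ has the following properties.
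\begin{enumerate}
\item[(C1)] Every fibre of $\gamma$ contains at most one ramification point, which is simple.
\item[(C2)] No non-trivial automorphism of the variety $E^2$ preserves $C$.
\end{enumerate}
Indeed, a failure of (C1) imposes two conditions on the jet of $C$ at one point, or three conditions on the jets at two points. For (C2) note that the automorphisms preserving $L$ form a finite group, which acts faithfully on $|L|$.

\begin{thm}\label{thm: equations}
Let $C$ be a plane curve satisfying \textup{(C1)} and let $Z$ be a non-empty projective scheme. There are a finite group $G$, finite $G$-sets $J$ and $I$, and a $G$-invariant subscheme $M\subset C^J\times E^I$, open and closed in an elementary subscheme of $(E^2)^J\times E^I$, such that
\[
M/G\longrightarrow\Sym^{|J|}C
\]
is a closed embedding with image isomorphic to $Z$.
\end{thm}

By the chain rule, a polynomial relation among slopes says that a certain finite scheme is non-reduced at the origin. We express this by listing all points of that scheme, with the origin appearing twice. The difficulty is to certify by elementary equations that the list is correct.

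\subsection{Traces}
Let $\log$ be the logarithm of the formal group of $E$. For a finite subscheme $\xi\subset E^K$, each coordinate $x$ defines an element
\[
\ell(x)=\bigl(\log(x-x(q))\bigr)_{q\in\xi}\in\bigoplus_{q\in\xi}\km_{\xi,q}.
\]
We call $\xi$ \emph{spanned} if these $K$ elements span the direct sum as a vector space.

Let $T\subset Y\times E^K$ be finite and flat of degree $d$ over a variety $Y$. Since we are in characteristic zero, the algebra of the relative symmetric power $\Sym^k(T/Y)$ is generated over $\ko_Y$ by the power sums $\mathrm p(h)=h(q_1)+\dots+h(q_k)$ for $h\in\ko_T$. The cycles of the fibres define a section $s\colon Y\to\Sym^d(T/Y)$, which pulls back $\mathrm p(h)$ to the trace of $h$. Composing $s$ with the sum in $E^K$ we get a morphism $\tr\colon Y\to E^K$. Let
\[
\Sigma_k\subset\Sym^k(T/Y)
\]
be the closed subscheme where the sum of the $k$ points equals $\tr(y)$.

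\begin{lem}\label{lem: trace}
If all fibres $T_y$ are spanned, then $s(Y)$ is an open and closed subscheme of $\Sigma_d$.
\end{lem}
\begin{proof}
The maximal ideal of any point of $\Sym^dT_y$ is generated by the $\mathrm p(h)$ with $h\in\bigoplus\km_{T_y,q}$, because the power sums of idempotents are locally constant. Since $\mathrm p$ is linear, it is generated by the $\mathrm p(\ell(x))$. At a point of $\Sigma_d$ these are exactly the local equations of $\Sigma_d$ in the fibre. Thus $\Sigma_d\to Y$ is finite and unramified, and so every section is open and closed.
\end{proof}

\subsection{A perturbation}
We need a uniform version of Tougeron's theorem that map germs are in general finite \cite{Tou72}. For $h=(h_1,\dots,h_r)$ in the maximal ideal of a local ring $\ko$, the \emph{colength} of $h$ is $\dim\ko/(h)$. By Nakayama's lemma it exceeds $\lambda$ if and only if $\dim\ko/((h)+\km^{\lambda+1})>\lambda$. This is a closed condition on the $\lambda$-jet of $h$.

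\begin{lem}\label{lem: Tougeron}
For every $n\geq1$ there is a $\lambda_0\geq n+2$ such that the following holds for all $r$ and all $\lambda\geq\lambda_0$. Among the $\lambda$-jets of maps $(\mathbb A^r,0)\to(\mathbb A^r,0)$, those of colength greater than $\lambda_0$ have codimension greater than $n$. The same is true among the jets with a fixed linear part of corank at most $n$.
\end{lem}
\begin{proof}
Linear maps of corank greater than $n$ have codimension greater than $n$, so it suffices to prove the second statement. If the corank is $c$, we may write $h=(h',h'')$, where $h'$ is a submersion and the $c$ components of $h''$ have no linear term. Fixing $h'$ and restricting $h''$ to $h'=0$, we reduce to the case where $r=c\leq n$ and the linear part vanishes.

Let $P$ be the space of $r$-tuples of polynomials with terms of degree $2,\dots,n+2$. If $h\in P$ has infinite colength, then some $h_i$ lies in one of the minimal primes of $(h_1,\dots,h_{i-1})$, and this prime is not maximal. Such a prime misses some coordinate $t$, and then $t^2,\dots,t^{n+2}$ are linearly independent modulo the prime. So infinite colength has codimension greater than $n$ in $P$.

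Since $P$ is noetherian, there is a $\lambda_0\geq n+2$ such that in $P$ a colength greater than $\lambda_0$ is infinite. The $\lambda$-jets of colength greater than $\lambda_0$ form a closed cone, which meets the linear subspace $P$ in codimension greater than $n$. Hence the cone itself has codimension greater than $n$.
\end{proof}

Let $C$ be any plane curve and $Y=C^n$. For $r>n$ and $y\in(E^2)^n$ put $m=n+r$ and
\[
W_y=(C-y_1)\times\dots\times(C-y_n)\times E^{r-n}\subset E^m.
\]
This is a smooth variety of dimension $r$ on which no non-zero homomorphism $E^m\to E$ is constant. It contains the origin if $y\in Y$.

\begin{prop}\label{prop: perturbation}
Let $r$ be sufficiently large in terms of $n$, and let $\Phi_0\colon E^m\to E^r$ be a homomorphism which is injective on $E^{r-n}$. Then there are a finite set $\Theta$ and, for $t\in\Theta$, homomorphisms $\mu_t\colon E^m\to E$, vectors $v_t\in\IZ^r$ and plane curves $D_t$ passing through the origin with slope $0$, such that the scheme
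\[
T_y=\Bigl\{(u,w)\in W_y\times E^\Theta\Bigm|(\mu_t(u),w_t)\in D_t\text{ for all }t,\ \ \Phi_0(u)+\sum_tv_tw_t=0\Bigr\}
\]
is finite and spanned in $E^m\times E^\Theta$ for every $y\in Y$.
\end{prop}
\begin{proof}
\emph{The linear data.} Put $\lambda=2^n\lambda_0$, $\kappa=\lambda+\binom{n+2}2$ and $\nu=\kappa!$. These numbers do not depend on $r$. Let $\Lambda$ be the set of non-zero linear forms in $m$ variables with coefficients in $\{0,\dots,\kappa\}$, at most $\kappa$ of which are non-zero. We claim:
\begin{enumerate}
\item[(a)] Let $u_0,\dots,u_k\in E^m$, where $k\leq n+1$ and $\nu(u_i-u_{i'})\neq0$ for $i\neq i'$. Call $\mu\in\Lambda$ \emph{separating} if the $\mu(u_i)$ are distinct. Then for $1\leq j\leq\lambda$ the $j$-th powers of the separating forms span all forms of degree $j$.
\end{enumerate}
Given a monomial of degree $j$, choose a set $A$ of at most $\kappa$ variables which contains those of the monomial and, for each pair $i\neq i'$, a coordinate in which $\nu(u_i-u_{i'})\neq0$. In the grid $\{0,\dots,\kappa\}^A$ the forms with $\mu(u_i)=\mu(u_{i'})$ make up a proportion of at most $1/(\kappa+1)$, because each line in that coordinate direction contains at most one of them. A non-zero polynomial of degree $j$ vanishes on a proportion of at most $j/(\kappa+1)$. So it cannot vanish on all separating forms in the grid, and by duality the monomial lies in the span of their $j$-th powers.

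Let $\Theta=\Lambda\times\{1,\dots,r^2\}$ and let $\mu_t$ be the first entry of $t$. The $r^2$ indices with the same form are called a \emph{block}. We choose the $v_t$ such that
\begin{enumerate}
\item[(b)] the matrix formed by any $n+1$ of them has, up to the order of the rows, an identity submatrix of size $n+1$;
\item[(c)] the vectors in each block span $\mathbb Q^r$.
\end{enumerate}
Condition (b) defines a superimposed code \cite{KS64}. If the $v_t\in\{0,1\}^r$ are chosen independently and uniformly at random, then (b) fails with probability at most $|\Theta|^{n+1}(1-2^{-n-1})^r$, and (c) fails modulo 2 with probability at most $|\Lambda|2^{r-r^2}$. Both tend to zero, because $|\Theta|$ is bounded by a polynomial in $r$. So a choice exists for large $r$. We also assume
\begin{equation}\label{eq: r large}
r^2-r-(n+1)\lambda>n+nr.
\end{equation}

\emph{The method of counting.} We take the $D_t$ to be independent general curves of high degree through the origin with slope $0$. Let $\tilde W_y\subset W_y\times E^\Theta$ be defined by the conditions $(\mu_t(u),w_t)\in D_t$, so that $T_y$ is the zero scheme of $\Phi=\Phi_0+\sum v_tw_t$ on $\tilde W_y$. For $q=(u,w)$ put $q(t)=(\mu_t(u),w_t)$, and let $e_t$ be the ramification index of $\alpha\colon D_t\to E$ at $q(t)$.

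We will exclude several phenomena that involve boundedly many points $q_i=(u_i,w_i)$ of one fibre. Each depends only on the \emph{base data} $(y,u_1,u_2,\dots)$ and on the $\lambda$-jets of the $D_t$ at the points $q_i(t)$. We treat separately the finitely many patterns that specify which $q_i(t)$ coincide and which are the origin.

For fixed base data the first coordinate of $q_i(t)$ is fixed. So the jet there varies in a space of dimension $\lambda+1$, or $\lambda-1$ at the origin. This is also the number of conditions that the jet imposes on $D_t$, and in high degree jets at different points impose independent conditions. Therefore a phenomenon does not occur for general $D_t$ if its codimension in the space of jets exceeds the dimension of the space of base data.

To estimate codimensions we move a jet at $(\alpha_0,\beta_0)$ by the \emph{shears}
\[
(\alpha,\beta)\longmapsto\bigl(\alpha,\ \beta+b+\exp\varphi(\log(\alpha-\alpha_0))\bigr),
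\]
where $b\in E$ and $\varphi$ is a polynomial of degree at most $\lambda$ with $\varphi(0)=0$. For a jet at the origin we require $b=0$ and $\varphi'(0)=0$. Shears form a group, so it suffices to bound the codimension in each orbit. They change the functions $w_t$, but neither the $e_t$ nor the truncated local rings of $\tilde W_y$ as algebras over those of $W_y$.

If $u\neq0$, then some $\mu\in\Lambda$ does not vanish at $u$, and by (c) the translations $b$ in its block move $\Phi(q)$ arbitrarily. Thus $\Phi(q)=0$ counts for $r$ conditions. Moreover, (a) and (c) give:
\begin{enumerate}
\item[(d)] If $0,u_1,\dots,u_k$ are as in (a), then shears change the jets of $\Phi$ at $q_1,\dots,q_k$ independently by arbitrary $\lambda$-jets of maps $W_y\to E^r$. At the origin they change it by arbitrary jets without constant and linear term.
\end{enumerate}

\emph{Step 1: at every point of $T_y$ we have $\sum(e_t-1)\leq n$, and $T_y\to E^m$ is unramified.}
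The opposite inequality imposes $n+1$ conditions, which are invariant under shears. If $u=0$, the base data have dimension $n$. Otherwise they have dimension $n+r$, and $\Phi(q)=0$ gives $r$ further conditions. This proves the inequality. A tangent vector to $T_y$ with $\dot u=0$ satisfies $\sum v_t\dot w_t=0$, and $\dot w_t=0$ unless $e_t>1$. By (b) it vanishes.

\emph{Step 2: distinct points $q,q'\in T_y$ satisfy $\nu(u-u')\neq0$.}
Assume otherwise, and let $\Theta'$ be the set of $t$ with $q(t)\neq q'(t)$. If $u\neq u'$, then $\Theta'$ contains a block. If $u=u'$, then $\sum_{t\in\Theta'}v_t(w_t-w_t')=0$ with all differences non-zero, so $|\Theta'|>n+1$ by (b). In both cases the $v_t$ with $t\in\Theta'$ have rank greater than $n$. For such $t$ one of $q(t),q'(t)$ is not the origin, so translations move $\Phi(q)-\Phi(q')$ in more than $n$ dimensions.

If $u$ or $u'$ is zero, the base data have dimension at most $n$ and we are done. Otherwise they have dimension at most $n+r$, and some coordinate or sum of two coordinates is non-zero at both $u$ and $u'$. Translations in its block add the same arbitrary element to $\Phi(q)$ and $\Phi(q')$. Hence $\Phi(q)=\Phi(q')=0$ imposes more than $n+r$ conditions.

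Since $0\in T_y$, we can from now on apply (a) and (d) to points of $T_y$.

\emph{Step 3: the local rings of $T_y$ have length at most $\lambda$.}
At the origin, $\tilde W_y\to W_y$ is \'etale and $\Phi$ has the same differential as $\Phi_0$, which has corank at most $n$. So the claim follows from (d) and Lemma \ref{lem: Tougeron}.

Let $q\neq0$. By Step 1 the complete local ring $\ko'$ of $\tilde W_y$ at $q$ is free of rank $\prod e_t\leq2^n$ over the complete local ring $\ko$ of $W_y$ at $u$. Let $P=(\km_\ko/\km_\ko^{\lambda+1})^r$ and $h_0=\log(\Phi-\Phi(q))$. The pairs $(c,h)\in\mathbb A^1\times P$ for which $ch_0+h$ has colength greater than $\lambda$ in $\ko'$ form a closed cone. On its slice $c=0$ the colength of $h$ in $\ko$ exceeds $\lambda_0$, so this slice has codimension greater than $n$ in $P$. Hence so does the slice $c=1$. Together with $\Phi(q)=0$ we get more than $n+r$ conditions, by (d).

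\emph{Step 4: apart from the origin, $T_y$ has at most $n$ non-reduced points.}
Assume there are $k=n+1$ of them. The base data have dimension $n+kr$ and the equations $\Phi(q_i)=0$ give $kr$ conditions, so it suffices to gain one more for each $i$.

If all $e_t$ equal 1 at $q_i$, then $d\Phi$ is singular at $q_i$, which is an independent condition by (d). Otherwise choose a $t$ with $e_t>1$. The vertical tangent at $q_i(t)$ is a shear-invariant condition, which is new unless we have already used the same jet for some $i'<i$. In that case $\mu_t(u_i)=\mu_t(u_{i'})$, which confines $u_i$ to a divisor in $W_y$ and lowers the dimension of the base data by one.

\emph{Step 5: the scheme $T_y$ is spanned.}
By Step 4 it suffices to show that the $\ell(x)$ span $\mathfrak n=\bigoplus_{i=0}^k\km_{T_y,q_i}$ for any distinct points $q_0=0,q_1,\dots,q_k$ of $T_y$ with $k\leq n$. By Step 3 we have $\dim\mathfrak n\leq(n+1)\lambda$.

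For a separating form $\mu$ let $U_\mu\subset\mathfrak n$ be the space of all $(\varphi_i(\log\mu(u-u_i)))_i$, where the $\varphi_i$ are polynomials allowed in shears at the respective points. By Step 1 and (a), the $U_\mu$ and the elements $\ell(x)$ for the coordinates $x$ of $E^m$ together span $\mathfrak n$. The latter supply the linear terms at $q_0$.

In each separating block choose $r$ indices whose $v_t$ form a basis, and call the other $r^2-r$ indices free. Arbitrary shears with $b=0$ at the free indices can be compensated at the basis indices, so that the jets of $\Phi$ do not change. Such shears leave $\mathfrak n$ unchanged and add to the free $\ell(w_t)$ independent arbitrary elements of $U_{\mu_t}$.

If the $\ell(x)$ do not span, then some non-zero functional on $\mathfrak n$ kills all of them. It is non-zero on some $U_\mu$, so for a fixed functional this imposes at least $r^2-r$ conditions. Letting the functional vary, we get codimension at least $r^2-r-(n+1)\lambda$. By \eqref{eq: r large} this exceeds the dimension $n+kr$ of the base data.
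\end{proof}

\subsection{Relations among slopes}

\begin{prop}\label{prop: slopes}
Let $C$ be a plane curve, $a\geq2$, $l\geq1$ and $n=al$. Denote by $t_{ij}$ the slopes on the factors of $Y=C^n$, and let $H\subset Y$ be the pullback of the divisor of multidegree $(1,\dots,1)$ in $(\IP^1)^n$ with affine equation
\[
\sum_{j=1}^a\prod_{i=1}^lt_{ij}=0.
\]
There is a presentable subscheme $H'$ with $H\subset H'\subset Y$ which coincides with $H$ on the open set where all $t_{ij}$ are finite.
\end{prop}
\begin{proof}
The divisor in $(\IP^1)^n$ is reduced and has no component on which some $t_{ij}$ is constant. So $H$ is generically reduced, and hence reduced.

Write $\alpha_{ij},\beta_{ij},z_1,\dots,z_{r-n}$ for the coordinates on $E^m$, and let $\Phi_0$ have the $r$ components
\[
\alpha_{1j}-z_1,\qquad\alpha_{i+1,j}-\beta_{ij}\quad(i<l),\qquad\sum_j\beta_{lj},\qquad z_2,\dots,z_{r-n}.
\]
The Jacobian of $\Phi_0|_{W_y}$ at the origin is a section of the canonical bundle of $Y$. Since $d\beta_{ij}=t_{ij}\,d\alpha_{ij}$, it equals $\pm\bigl(\sum_j\prod_it_{ij}\bigr)\bigwedge d\alpha_{ij}$, so its divisor is $H$. Where all $t_{ij}$ are finite the corank is at most one, because a vector in the kernel is determined by $dz_1$.

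Proposition \ref{prop: perturbation} gives a scheme $T\subset Y\times E^K$, where $K=m+|\Theta|$. It contains the zero section. Near the origin, $T_y$ is the zero scheme of a map $W_y\to E^r$ with the same differential as $\Phi_0$.

The definition of $T_y$ makes sense for all $y\in E^{2n}$ and locally consists of $K$ equations. So over a neighbourhood of $Y$ in $E^{2n}$ we get a finite flat scheme, of degree $d$ say. A rational map between abelian varieties is a morphism, and thus $\tr$ extends to a morphism $E^{2n}\to E^K$. Consequently
\[
N=\{(y,q_3,\dots,q_d)\mid y\in Y,\ q_i\in T_y,\ q_3+\dots+q_d=\tr(y)\}
\]
is elementary. Its quotient by the symmetric group $\mathfrak S_{d-2}$ is $\Sigma_{d-2}$.

Adding the zero section twice gives a map $\Sigma_{d-2}\to\Sigma_d$. It is a closed embedding, because it pulls back $\mathrm p(h)$ to $\mathrm p(h)+2h(0)$. Let $H'$ be the preimage of $s(Y)\cong Y$. This is a closed subscheme of $Y$, and by Lemma \ref{lem: trace} it is open and closed in $\Sigma_{d-2}$. Its preimage in $N$ shows that it is presentable.

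A point $y$ lies in $H'$ if and only if $T_y$ is non-reduced at the origin, that is, if and only if $y\in H$. Since $H$ is reduced, we get $H\subset H'$.

Conversely, take a point of $H'$ with values in a local Artin ring $A$, at which all slopes are finite. As the corank is one, the part of $T_A$ supported at the origin has the algebra $A[z]/(zP(z))$, where $P$ is monic and $z=0$ is the zero section. The Jacobian ideal, which defines $H$, is generated by $P(0)$. Pushing cycles forward along $z$ turns them into monic polynomials, and turns $s$ into the characteristic polynomial $zP(z)$. By the definition of $H'$ this is divisible by $z^2$. So $P(0)=0$ and our point lies in $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: equations}]
Embed $Z$ in $\IP^b=\Sym^b\IP^1$ with $b\geq1$, and let $Z_1\subset(\IP^1)^b$ be its preimage. We first show that the preimage of $Z_1$ under $\gamma^b\colon C^b\to(\IP^1)^b$ is presentable. It suffices to do this for the divisor of a non-constant multihomogeneous form $F$.

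For $k=0,\dots,b$ let $C_k$ be the image of $C$ under the automorphism $\psi_k(\alpha,\beta)=(\alpha+k\beta,\beta)$. Its slope is $t=\gamma/(1+k\gamma)$. Write $F$ in the corresponding affine coordinates $t_1,\dots,t_b$ as a sum over all monomials allowed by its multidegree, including those with coefficient zero. Inserting factors $1$, we obtain an expression $\sum_j\prod_it_{ij}$ in which each $t_{ij}$ is a coordinate or a constant.

Every constant is the slope at some point of $C_k$. So this substitution is induced by a morphism $(E^2)^b\to(E^2)^n$ that maps $C^b$ to $C_k^n$ and whose components are constant or projections followed by $\psi_k$. Apply Proposition \ref{prop: slopes} to $C_k$. The pullback of $H$ to $C^b$ is the divisor of $F$ plus an effective divisor supported where some $t_i$ is infinite. Hence the pullback of $H'$ is presentable, contains the divisor of $F$, and coincides with it where all $t_i$ are finite. As $k$ varies these open sets cover $C^b$, so the intersection of the $b+1$ pullbacks is the divisor of $F$.

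Next let $e=\deg\gamma$ and view $C\subset\IP^1\times E^2$ as a finite flat scheme over $\IP^1$. Its fibres are spanned by (C1), and $\tr\colon\IP^1\to E^2$ is constant. By what we just proved, the subscheme of $C^e$ given by
\[
\gamma(q_1)=\dots=\gamma(q_e),\qquad q_1+\dots+q_e=\tr
\]
is presentable. By Lemma \ref{lem: trace} the preimage $\tilde C$ of $s(\IP^1)$ is open and closed in it. Thus $\tilde C$ is presentable, and $\tilde C/\mathfrak S_e=\IP^1$.

It follows that $V=\tilde C^b\times_{(\IP^1)^b}Z_1\subset C^J$ is presentable, where $|J|=eb$. It is invariant under the permutation group $G_0=\mathfrak S_e^b\rtimes\mathfrak S_b$, and $V/G_0=Z$. The induced map $Z\to\Sym^{eb}C$ is given by pullback of divisors along $\gamma$, so it is a closed embedding.

Finally, let $M_1\subset C^J\times E^{I'}$ with group $G_1$ be a presentation of $V$, and put
\[
M=\{(q,(w_h)_{h\in G_0})\mid(h^{-1}q,w_h)\in M_1\text{ for all }h\in G_0\}.
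\]
This is open and closed in an elementary subscheme. The group $G=G_1^{G_0}\rtimes G_0$ acts on it by permuting coordinates, and $M/G=V/G_0=Z$.
\end{proof}

\section{The family}\label{sect: family}

Fix a non-empty projective scheme $Z$ over $\Qbar$ and a plane curve $C$ satisfying (C1) and (C2). Let $M$ and $G$ be as in Theorem \ref{thm: equations}, and let $\mathcal I$ be the $G$-set of all $E$-valued coordinates. We pass to a trivalent system in three steps.

First, every morphism $E^{\mathcal I}\to E$ is a sum of a constant and of unit multiples of coordinates. Introducing variables for partial sums, we see that $M$ is open and closed in the solution scheme $N$ of a system. For every $j\in J$ we add the equation which says that the $j$-th point lies on $C$, and we call these equations \emph{marked}. We make the system connected by also introducing the partial sums of all variables.

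Second, we take a copy of this system for every $h\in G$, with variables $x_{i,h}$. We add the equation $x_{i,h}-x_{i',h'}+0=0$ whenever $i,i'\in\mathcal I$, $h\neq h'$ and $hi=h'i'$. Left multiplication on $h$ is a free action of $G$ on variables and on equations. The new solution scheme is the intersection of the $G$-translates of $N$, so $M$ is still open and closed in it.

Third, we replace a variable that occurs $k$ times by $k$ variables, one for each occurrence, and join them in a cycle by $k$ equations $x-x'+0=0$. Since $G$ acts freely, this can be done equivariantly.

We obtain a trivalent system with a free action of $G$. Its $|G||J|$ marked equations define a morphism
\begin{equation}\label{eq: theta}
\theta\colon M\longrightarrow M/G=Z\hookrightarrow\Sym^{|J|}C\hookrightarrow\Sym^{|G||J|}C.
\end{equation}
The last map multiplies divisors by $|G|$; it is a closed embedding in characteristic zero.

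We now make the choices in Construction \ref{Construction} equivariantly. For the gates of the marked equations we use copies of one \emph{special} cap, which we choose last. We take the genus of its curve $R'$ so large that a resolution of the special cap has larger irregularity than a resolution of any other irreducible component of $X$. This is possible because the latter irregularities are bounded independently of the solution.

\begin{prop}\label{prop: family}
There is a $G$-equivariant flat family $\mathfrak X\to M$ of Gorenstein stable surfaces whose fibres are the surfaces of Construction \ref{Construction}.
\end{prop}
\begin{proof}
The caps are constant, and the junctions form a flat family over $E$. The gates form flat families over $E^2$ or over a plane curve, because each centre is the intersection of two relative Cartier divisors without common components in any fibre. Pulling back to $M$ we get a flat projective family $(\bar{\mathfrak X},\bar{\mathfrak D})$, and $\tau$ is defined on the whole of $\bar{\mathfrak D}$. For the pushout $\pi\colon\bar{\mathfrak X}\to\mathfrak X$ we have an exact sequence
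\[
0\to\pi_*\ko_{\bar{\mathfrak X}}(-\bar{\mathfrak D})\to\ko_{\mathfrak X}\to\ko_{\mathfrak D}\to0.
\]
So $\mathfrak X$ is flat over $M$ and its formation commutes with base change. The fibres are stable by Proposition \ref{prop: stable}, and $G$ acts by permuting the pieces.
\end{proof}

\section{Infinitesimal deformations}\label{sect: deformations}

From now on we work over $\IC$. Deformations are over a local Artin $\IC$-algebra $A$, and an index $A$ denotes the trivial deformation. Let $X$ be the surface attached to a solution $x$ of a trivalent system.

At normal crossing points of $D$ the line bundle $\mathcal N$ is the sheaf $\kt^1_X$ \cite{Fri83}. As in \cite{Tzi10, Rol16}, its lack of sections prevents a smoothing. We need this in the following form.

\begin{lem}\label{lem: unglue}
Every deformation of $X$ is the pushout of a deformation of $(\bar X,\bar D,\tau)$.
\end{lem}
\begin{proof}
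We show by induction on the length of $A$ that, analytically locally along $D$, a deformation $\mathcal X$ is again of the form \eqref{eq: local}, with $F$ defined over $A$. This suffices. Indeed, the branches $u=F=0$ and $v=F=0$ and their intersection are flat, and $\mathcal X$ is their pushout. Each branch is the schematic closure of its part outside $D$, so the branches are canonical and patch together.

Let $A'\to A$ be a small extension with kernel $(\varepsilon)$, and assume the claim over $A$. Over $A'$ the equations lift to $uv=\varepsilon\varphi$ and $F'=0$. For any other choice of coordinates, $u$ and $v$ are replaced by $au+\varepsilon s$ and $bv+\varepsilon s'$ with units $a,b$, and then $\varphi|_D$ is multiplied by $ab$. So the functions $\varphi|_D$ define a section of $\mathcal N$, which vanishes by Proposition \ref{prop: stable}. Thus $\varphi=\varphi_1u+\varphi_2v+\varphi_3F$, and the equations become $(u-\varepsilon\varphi_2)(v-\varepsilon\varphi_1)=F'=0$.
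\end{proof}

Recall that if $\pi\colon\tilde V\to V$ is proper with $R\pi_*\ko_{\tilde V}=\ko_V$, then for every deformation $\tilde{\mathcal V}$ of $\tilde V$ the sheaf $\pi_*\ko_{\tilde{\mathcal V}}$ defines a deformation $\mathcal V$ of $V$, to which $\pi$ extends \cite[\S1]{Wah76}.

\begin{lem}\label{lem: blow down}
Let $\pi\colon\tilde V\to V$ be the blow-up in an admissible centre $\xi$ for $D_1,\dots,D_k$. Every deformation of $(\tilde V,\tilde D_1,\dots,\tilde D_k)$ arises from a deformation $(\mathcal V,\mathcal D_1,\dots,\mathcal D_k)$ by blowing up a subscheme $\Xi$. Near a point $z$ where $\xi=D_i\cap D_j$ we have $\Xi=\mathcal D_i\cap\mathcal D_j$, and this is contained in every $\mathcal D_l$ through $z$.
\end{lem}
\begin{proof}
The maps $\tilde{\mathcal D}_l\to\mathcal V$ are closed embeddings, since this holds on the closed fibre. Their images $\mathcal D_l$ are flat, hence relative Cartier divisors. If $z\in D_l$, then over a neighbourhood of $z$ the difference $\pi^*\mathcal D_l-\tilde{\mathcal D}_l$ is a relative effective Cartier divisor that lifts $e_z$. Since $H^0(\ko_{e_z}(e_z))=0$, there is only one such lift $\mathcal E$.

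Over this neighbourhood $\tilde{\mathcal D}_i$ and $\tilde{\mathcal D}_j$ are disjoint, so the ideal of $\Xi=\mathcal D_i\cap\mathcal D_j$ pulls back to $\ko(-\mathcal E)$. The resulting map from $\tilde{\mathcal V}$ to the blow-up of $\Xi$ is an isomorphism on the closed fibre, hence an isomorphism. Finally, $\mathcal E\cong\Xi\times\IP^1$ maps to $\mathcal D_l$, so $\Xi\subset\mathcal D_l$.
\end{proof}

\begin{lem}\label{lem: maps}
Let $h\colon\Gamma\to F$ be a finite map from a stable curve to a smooth curve of genus at least 2. Let $h_i\colon\mathcal G\to\mathcal F_i$, for $i=1,2$, be deformations of $h$ with the same source. Then there is a unique isomorphism of deformations $\mathcal F_1\cong\mathcal F_2$, and it carries $h_1$ to $h_2$.
\end{lem}
\begin{proof}
Uniqueness holds because $H^0(\kt_F)=0$. For the rest we use induction over small extensions. The difference of $\mathcal F_1$ and $\mathcal F_2$ lies in the kernel of $H^1(\kt_F)\to H^1(h^*\kt_F)$, which is zero because the trace splits $\ko_F\to h_*\ko_\Gamma$. The two maps then differ by an element of $H^0(h^*\kt_F)=0$.
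\end{proof}

We also use two standard facts. Every deformation of a product of two smooth curves of genus at least 2 is a product. And if $\Gamma$ is a reduced connected fibre of a fibration of a smooth surface $V$, then every deformation of $\Gamma$ inside $V_A$ is the fibre over a unique $A$-valued point, because the normal bundle has only constant sections.

\begin{lem}\label{lem: caps}
A deformation of a cap with its boundary, to which the glueing maps between the $\Delta_i$ extend, is trivial.
\end{lem}
\begin{proof}
By Lemma \ref{lem: blow down} it comes from a product $\mathcal R'\times\mathcal R$, in which the deformations of the $\Delta_i$ are graphs of maps $\mathcal R'\to\mathcal R$. The glueing maps lift $\sigma_1$ and $\sigma_2$ to $\mathcal R'$. The Galois-invariant part of $H^1(\kt_{R'})$ is $H^1(\kt_{\IP^1}(-0-1-\infty))=0$, so $\mathcal R'$ is trivial by induction on the length of $A$. By Lemma \ref{lem: maps} the curve $\mathcal R$ and all the graphs are trivial as well. The deformation of $R_0$ is a fibre which contains the constant section $(\Delta_1\cap\Delta_2)_A$ at the triple point, so it is trivial too. These curves determine the centre of the blow-up.
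\end{proof}

\begin{prop}\label{prop: universal}
Every deformation of $X$ over $A$ is induced by a unique $A$-valued solution of the system lifting $x$.
\end{prop}
\begin{proof}
By Lemma \ref{lem: unglue} we have deformations of all pieces, glued along deformations of their boundary curves. Call a deformation of $\Gamma(c)$ \emph{standard} if it is isomorphic, as a deformation, to $\Gamma(\tilde c)$ for some $\tilde c\in E(A)$ lifting $c$. By Lemma \ref{lem: maps} it then has only one map to $S_A$ that lifts the inclusion, so $\tilde c$ is unique. This proves the uniqueness statement.

The caps are trivial by Lemma \ref{lem: caps}. So a curve belonging to a constant $c$ is standard, with $\tilde c=c$.

For a junction the projection to $\Gamma(c)$ extends to the deformation. It becomes a $\IP^1$-bundle with three disjoint sections, hence a product. If one of its boundary curves is standard, then all three are, with the same $\tilde c$.

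Now consider a gate with one standard boundary curve. By Lemma \ref{lem: blow down}, applied once or twice, its deformation is determined by a deformation $\mathcal B\times\mathcal B'$ of $S$ together with deformations of the three curves. Applying Lemma \ref{lem: maps} to the two projections of the standard curve, we identify this surface with $S_A$. Then the deformations of the $\Gamma_k(c_k)$ are fibres $\Gamma_k(\tilde c_k)$, so they are all standard.

By Lemma \ref{lem: blow down} the third curve contains $\Gamma_0(\tilde c_0)\cap\Gamma_1(\tilde c_1)=g^{-1}(\tilde c_0,\tilde c_1)$, which is faithfully flat over $A$. For type (I) this gives $\tilde c_0+\tilde c_1+\tilde c_2=0$. For type (II) the third curve is glued to a cap, so it is trivial, and by Lemma \ref{lem: maps} it is embedded as $R_A\subset S_A$. This gives $(\tilde c_0,\tilde c_1)\in C(A)$.

The system is connected and contains a constant. Hence all curves belonging to entries are standard, and their parameters form a solution over $A$. We have seen that the deformed pieces are those attached to this solution. The glueing maps agree as well, because stable curves have no infinitesimal automorphisms.
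\end{proof}

\section{Proof of Theorem A}\label{sect: proof}

Stable surfaces with fixed $K^2$ and $\chi$ form a proper Deligne--Mumford stack over $\mathbb Q$ with projective coarse moduli space \cite{Kol23, Fuj18}. So the conditions in Theorem A are necessary.

Conversely, let $Z$ be connected, projective and defined over $\Qbar$, and let $\mathfrak X\to M$ be the family of Proposition \ref{prop: family}. Its fibres are Gorenstein, so their deformations as stable surfaces are just their flat deformations. Since $M$ is open in the solution scheme, the map from $M$ to the moduli stack is \'etale by Proposition \ref{prop: universal}. Since $M$ is projective, the image is an open and closed substack $\mathcal U$. Its coarse space $U$ is open and closed in the moduli space, and by equivariance $M\to U$ factors through $Z=M/G$.

To construct an inverse of $Z\to U$ we show that the morphism $\theta$ of \eqref{eq: theta} descends to $\mathcal U$. So let $x,x'\in M(A)$ for a local Artin algebra $A$, and let $\mathfrak X_x\cong\mathfrak X_{x'}$ be an isomorphism over $A$. We have to prove that $\theta(x)=\theta(x')$.

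The special caps are recognised by their irregularity, and the marked gates are the components adjacent to them. Thus the isomorphism maps the marked gates of $x$ bijectively to those of $x'$. It does so over $A$, and it respects the boundaries, because the branches in Lemma \ref{lem: unglue} are canonical.

Assume the gate at $p\in C(A)$ is mapped to the gate at $p'\in C(A)$. The contraction of a gate to its canonical model $S$ is intrinsic, so we get an automorphism of $S_A$. As $H^0(\kt_S)=0$, it comes from an automorphism $\sigma$ of $S$. This preserves $R=g^{-1}(C)$, the curve glued to the special cap. It maps the fibres of $g_0$ and $g_1$ belonging to $p$ to those belonging to $p'$, in some order.

A fibration with connected fibres is determined by any one of its fibres. Hence $\sigma$ permutes the two fibrations and descends along $g$ to an automorphism of $E^2$ that preserves $C$. By (C2) this is the identity. Since $\sigma$ maps $g^{-1}(p)$ to $g^{-1}(p')$, we get $p=p'$, and therefore $\theta(x)=\theta(x')$.

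So $\theta$ induces a morphism $\mathcal U\to Z$, and hence a morphism $U\to Z$. Both $Z\to U$ and $U\to Z$ are compatible with the epimorphisms $M\to Z$ and $M\to U$, so they are inverse to each other. Thus $Z$ is isomorphic to the connected component $U$. By Proposition \ref{prop: stable} all surfaces in $U$ are reducible local complete intersections; in particular, none of them is smoothable. \qed

\end{document}
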